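\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumitem}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\setlist[enumerate,1]{label=(\roman*)}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}

\title{\textbf{On Skolem's exponential local--global principle in positive characteristic}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Skolem's conjecture over every finitely generated ring whose characteristic is a prime power: a system of exponential equations that is solvable modulo every ideal of finite index is solvable. As a consequence, finite products of cyclic subgroups are profinitely closed in finitely generated linear groups over fields of positive characteristic.
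\end{abstract}

\section{Introduction}

Throughout, $p$ is a prime and rings are commutative and unital. A ring is finitely generated if it is so as a $\Z$-algebra, and an ideal $I\subseteq R$ has finite index if $R/I$ is finite. We write $\N=\{0,1,2,\dots\}$, and $\Zh$ is the profinite completion of $\Z$. The maximum norm of an integer vector $x$ is $|x|$. A character of $\Z^r$ is a homomorphism from $\Z^r$ to a multiplicative group. An \emph{exponential sum} over $R$ is a function $E(x)=c_1\chi_1(x)+\dots+c_k\chi_k(x)$ on $\Z^r$, where $c_i\in R$ and the $\chi_i$ are characters with values in $R^\times$. The values of the $\chi_i$ on the standard basis are called the bases of $E$.

Skolem's conjecture \cite{Sko37}, also known as the exponential local--global principle, dates from 1937. It predicts that an exponential sum over a ring of $S$-integers has a zero as soon as it has a zero modulo every nonzero ideal. Over number fields it is open even for $r=1$; see \cite{Bac26} for a recent account. Over global function fields it has been studied by Sun. He conjectured more precisely that the global solutions are dense in the adelic ones \cite[Conjecture 1]{Sun16}. The earlier results closest to ours are the following.
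\begin{enumerate}
\item
The principle holds when the bases generate a group of rank one. For $r=1$, this is due to Bartolome, Bilu and Luca \cite{BBL13} over number fields, and to Huang, Schweizer and Wang \cite{HSW14} for algebraic functions. Sun \cite{Sun16} proved his conjecture for groups of rank one and arbitrary systems of equations.
\item
Over function fields, groups of higher rank are treated in \cite{Sun10,Sun11}, under additional hypotheses on the equations.
\end{enumerate}

The difficulty in characteristic $p$ comes from the Frobenius map. The equation $(1+t)^x=1+t^x$ has the solutions $x=1,p,p^2,\dots$, and these accumulate at uncountably many points of $\Zh$. So the adelic solutions cannot be confined to finitely many cosets. Such a confinement underlies the work on the analogous problem for abelian varieties in \cite{PV10,CV26,Cre25}, where it is obtained from non-isotriviality hypotheses. A torus is always isotrivial. The \emph{exact} solutions are well understood, over fields by \cite{MS04,Der07,DM12} and over rings and modules by Dong and Shafrir \cite{DS26}. But these descriptions do not say whether a solution of all the congruences must come from exact solutions.

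We will work with a class of functions that contains the exponential sums.

\begin{definition}\label{def:rec}
Let $R$ be a finitely generated ring and let $V$ be a finitely generated $R$-module. Let $\sigma_1,\dots,\sigma_r$ be the operators on functions $\Z^r\to V$ that shift one variable by $1$.
\begin{enumerate}
\item
A function $E:\Z^r\to V$ is \emph{recurrent} if there is a monic $f\in R[T]$ with $f(0)\in R^\times$ such that $f(\sigma_j)E=0$ for all $j$.
\item
A point $\gamma\in\Zh^r$ is a \emph{profinite zero} of a recurrent function $E$ if, for every ideal $I$ of finite index, we have $E(x)\in IV$ for all $x\in\Z^r$ sufficiently close to $\gamma$.
\end{enumerate}
\end{definition}

\begin{remark}\label{rem:rec}
\begin{enumerate}
\item
Exponential sums are recurrent, and remain so if their coefficients are allowed to be polynomials in $x$. So are two-sided linear recurrence sequences with invertible extreme coefficients. A system of $k$ equations is handled by taking $V=R^k$.
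\item
If $I$ has finite index, then $T$ is a unit of the finite ring $(R/I)[T]/(f)$. Hence $E$ modulo $IV$ is periodic and extends to a locally constant function on $\Zh^r$. By compactness, $E$ has a profinite zero if and only if it has a zero modulo $IV$ for every such $I$.
\item
Let $R\to R'$ be a homomorphism of finitely generated rings, and let $\varphi$ be an $R$-linear map from $V$ to a finitely generated $R'$-module. Then $\varphi\circ E$ is recurrent over $R'$, and every profinite zero of $E$ is a profinite zero of $\varphi\circ E$.
\end{enumerate}
\end{remark}

Here is our main result.

\begin{theorem}\label{thm:main}
Let $R$ be a finitely generated ring whose characteristic is a power of $p$. Let $V$ be a finitely generated $R$-module and let $E:\Z^r\to V$ be recurrent. Then every profinite zero of $E$ is a limit of zeros of $E$ in $\Z^r$. In particular, if $E$ has a zero modulo $IV$ for every ideal $I$ of finite index, then $E$ has a zero.
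\end{theorem}

There is no restriction on the rank of the bases, on the number of variables or on the dimension of $R$, and $R$ may have nilpotents. The case of a ring of $S$-integers gives Sun's conjecture.

\begin{corollary}\label{cor:sun}
Let $K$ be a global function field, let $\Omega$ be a cofinite set of its places, and let $\Gamma\subseteq K^\times$ be a finitely generated subgroup. Let $X\subseteq\mathbb{A}^l_K$ be a closed subvariety. Then, with closures taken in $\prod_{v\in\Omega}(K_v^\times)^l$,
$$\overline{\Gamma^l}\cap\prod_{v\in\Omega}X(K_v)=\overline{\Gamma^l\cap X(K)}.$$
\end{corollary}

The general form of the theorem also has consequences for groups and for dynamics.

\begin{corollary}\label{cor:groups}
Let $R$ be a ring of prime power characteristic and let $G\subseteq\mathrm{GL}_d(R)$ be a finitely generated group. If $A_1,\dots,A_k$ are finitely generated virtually abelian subgroups of $G$, then the set $A_1A_2\cdots A_k$ is closed in the profinite topology of $G$.
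\end{corollary}

\begin{corollary}\label{cor:dyn}
Let $R$ be as in Theorem \ref{thm:main}. Let $\Phi$ be an $R$-automorphism of $\mathbb{A}^d_R$ whose iterates $\Phi^x$, $x\in\Z$, have bounded degree. Let $P\in R^d$ and let $Y\subseteq\mathbb{A}^d_R$ be a closed subscheme. If the orbit $\{\Phi^x(P)\mid x\in\Z\}$ meets $Y$ modulo every ideal of finite index, then it meets $Y(R)$.
\end{corollary}

\begin{remark}
\begin{enumerate}
\item
For free groups, Corollary \ref{cor:groups} is a case of the theorem of Ribes and Zalesskii \cite{RZ93}. Its analogue over $\Z$ fails for nilpotent groups \cite{LW79}. Corollary \ref{cor:dyn} is a dynamical Hasse principle of the kind introduced by Hsia and Silverman \cite{HS09}, for two-sided orbits.
\item
We prove nothing new over number fields. We also do not treat characteristics with two distinct prime factors. In subsection 5.1 we show that characteristic $6$ already contains instances of Skolem's conjecture over $\Z$.
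\end{enumerate}
\end{remark}

Our starting point is the method of Xie and Yang \cite{XY24} for the dynamical Mordell--Lang problem. They describe an intersection by the $F$-sets of Moosa and Scanlon \cite{MS04}, and then read off that the exponents involved are combinations of boundedly many powers of $p$. Sets of exponents of this shape go back to Derksen \cite{Der07}. We apply this to profinite exponents. Since $F$-sets describe only exact solutions, we first have to turn a congruence into an equation. We use moduli that make all $M$-th powers of units trivial, as in the rank one results. We then multiply the congruence by an auxiliary polynomial, chosen so that all exponents in the product are close to each other modulo $M$. A count of zeros in the style of Stepanov shows that the resulting sum vanishes exactly.

The paper is arranged as follows. Section 2 collects three tools: sparse profinite integers, unit equations and a zero estimate. Section 3 proves Theorem \ref{thm:main} for exponential sums over domains. Section 4 deduces the general case by means of Witt vectors, and proves the corollaries. Section 5 concerns the limits of the principle. There we use another idea of \cite{XY24}, the pairing of a torus with a supersingular elliptic curve, to show that it fails for translations of semiabelian varieties.

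\section{Preparations}

This section contains the three ingredients needed in Section 3.

\subsection{Sparse profinite integers}

Let $\Pi$ be the closure of $\{1,p,p^2,\dots\}$ in $\Zh$.

\begin{definition}
An element $z\in\Zh$ is \emph{sparse} if some positive multiple of $z$ is a finite $\Z$-linear combination of elements of $\Pi$. We write $\cS$ for the set of sparse elements.
\end{definition}

Thus $\cS$ is a subgroup containing $\Z$, and $\Zh/\cS$ is torsion-free. Sparse vectors have small representatives for suitable moduli.

\begin{lemma}\label{lem:gap}
Let $s\in\cS^a$. There are an integer $N\geq1$ and, for all large $\nu$, an integer $m_\nu\geq\nu!$ and a vector $s_\nu\in\Z^a$ such that, with $M_\nu=p^{m_\nu}(p^{\nu!}-1)$,
$$Ns_\nu\equiv Ns\pmod{M_\nu}\qquad\text{and}\qquad |s_\nu|=o(M_\nu).$$
Moreover $M_\nu\to0$ in $\Zh$ and $s_\nu\to s$ in $\Zh^a$.
\end{lemma}

\begin{proof}
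Write $Ns=c_0+\sum_{j=1}^k\pi_jc_j$, where $c_j\in\Z^a$ and each $\pi_j\in\Pi$ is a limit of powers of $p$ with exponents tending to infinity. Allowing $c_1=0$, we may assume $k\geq1$.

Put $n=\nu!$. For each $j$ choose $e_j\geq2n$ with $\pi_j\equiv p^{e_j}$ modulo $p^{2n}(p^n-1)$. The classes of the $e_j$ cut the cycle $\Z/n\Z$ into at most $k$ arcs, so one arc has length at least $n/k$. Let $m=m_\nu\in[n,2n)$ represent the end point of that arc. Then each $e_j$ is congruent modulo $n$ to an integer $e_j'$ with
$$m\leq e_j'\leq m+n-n/k.$$
As $e_j,e_j'\geq m$, we have $\pi_j\equiv p^{e_j'}\pmod{M_\nu}$. Also $p^{e_j'}\leq2p^{-n/k}M_\nu$. Hence the integer vector $t_\nu=c_0+\sum_jp^{e_j'}c_j$ is congruent to $Ns$ modulo $M_\nu$ and has norm $o(M_\nu)$.

Every positive integer divides $M_\nu$ for large $\nu$. In particular $N$ then divides $t_\nu$, and $s_\nu=t_\nu/N$ is congruent to $s$ modulo $M_\nu/N$. All the assertions follow.
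\end{proof}

\subsection{Unit equations}

We need the theorem of Moosa and Scanlon only for split tori. There the Frobenius endomorphism is the $p$-th power map, so it preserves every subgroup. We use the formulation recalled in \cite[Theorem 2.4]{XY24}; see also \cite{DM12}.

\begin{theorem}[{\cite[Theorem B]{MS04}}]\label{thm:MS}
Let $K$ be an algebraically closed field of characteristic $p$. Let $X\subseteq\mathbb{G}_m^k$ be a closed subvariety over $K$ and let $G\subseteq(K^\times)^k$ be a finitely generated subgroup. Then $X(K)\cap G$ is a finite union of sets $C\cdot\Delta$, where $\Delta$ is a subgroup of $G$ and
$$C=\{\alpha_0\,\alpha_1^{p^{hn_1}}\cdots\alpha_d^{p^{hn_d}}\mid n_1,\dots,n_d\in\N\}$$
for some $h,d\geq1$ and $\alpha_0,\dots,\alpha_d\in(K^\times)^k$.
\end{theorem}

If $\Gamma$ is a free multiplicative group with a chosen basis of $\rho$ elements, we write $\log:\Gamma\to\Z^\rho$ for the corresponding isomorphism.

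\begin{proposition}\label{prop:unit}
Let $K$ be a field of characteristic $p$, let $\Gamma\subseteq K^\times$ be free of rank $\rho$, and let $c_0,\dots,c_k\in K^\times$. Let $\mathcal{U}\subseteq\Gamma^k$ be the set of solutions of
$$c_0+c_1u_1+\dots+c_ku_k=0$$
for which no proper nonempty subsum vanishes. Then the closure of $\log\mathcal{U}$ in $\Zh^{\rho k}$ is contained in $\cS^{\rho k}$.
\end{proposition}

\begin{proof}
We may assume that $K$ is algebraically closed. Apply Theorem \ref{thm:MS} to this hyperplane and to $\Gamma^k$. Suppose that $u$ lies in a piece $C\cdot\Delta$ such that $\Delta$ contains an element $w\neq1$. Then $c_0+\sum_ic_iu_iw_i^j=0$ for all $j\in\Z$. Distinct characters of $\Z$ are linearly independent, so the proper subsum $c_0+\sum_{w_i=1}c_iu_i$ vanishes. Therefore $\mathcal{U}$ is covered by finitely many of the sets $C$.

Extend $\log$ to a homomorphism $K^\times\to\mathbb{Q}^\rho$. For a given $C$, choose $N\geq1$ such that all the vectors $a_i=N\log\alpha_i$ are integral. Then $N\log(\mathcal{U}\cap C)$ lies in the compact set $a_0+\Pi a_1+\dots+\Pi a_d$. So does $Nz$, for every $z$ in the closure of $\log(\mathcal{U}\cap C)$. Hence the coordinates of $z$ are sparse.
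\end{proof}

\subsection{A zero estimate}

Let $R$ be a finitely generated domain of characteristic $p$, with a fixed finite set of generators. The \emph{size} of $y\in R$ is the least $D\in\N$ such that $y$ is a polynomial over $\F_p$ of degree at most $D$ in the generators. For $M=p^m(p^n-1)$ with $m\geq0$ and $n\geq1$, put
$$I_M=\big((y^{p^n}-y)^{p^m}\ \big|\ y\in R\big)\subseteq R.$$
This ideal has finite index, and $u^M\equiv1\pmod{I_M}$ for every $u\in R^\times$.

\begin{lemma}\label{lem:zero}
There are $\delta>0$ and $n_0\geq1$ with the following property. If $M=p^m(p^n-1)$ and $n_0\mid n$, then every nonzero element of $I_M$ has size greater than $\delta M$.
\end{lemma}

\begin{proof}
Let $d=\dim R$. If $d=0$, then $R$ is a finite field, and $n_0=[R:\F_p]$ gives $I_M=0$. Assume $d\geq1$. Choose a separating transcendence basis $t_1,\dots,t_d\in R$ of the fraction field and put $P=\F_p[t_1,\dots,t_d]$. There is a nonzero $h\in P$ such that $R[1/h]$ is finite, free and \'etale over $P[1/h]$, say of rank $\kappa$. By the Lang--Weil estimate \cite{LW54}, applied to one geometric component, we can choose $n_0$ such that $\operatorname{Spec}R[1/h]$ has at least $Q^d/2$ points over $\F_Q$ whenever $Q=p^n$ and $n_0\mid n$.

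Let $y\in I_M$ be nonzero, of size $D$. Each generator of $R$ acts on $R[1/h]$ by a fixed matrix over $P[1/h]$. So the norm of $y$, multiplied by a suitable power of $h$, is a nonzero polynomial $G\in P$ of degree at most $cD$. Here $c\geq1$ does not depend on $y$ or $M$. By the Cayley--Hamilton theorem, $G\in yR[1/h]$.

Consider an $\F_Q$-point of $\operatorname{Spec}R[1/h]$, with maximal ideal $\mathfrak{m}\subseteq R[1/h]\otimes_{\F_p}\F_Q$. Every generator of $I_M$ lies in $\mathfrak{m}^{p^m}$, and hence so does $G$. By \'etaleness, the completed local ring at this point is that of $\mathbb{A}^d_{\F_Q}$ at its image. Thus $G$ vanishes to order at least $p^m$ at no fewer than $Q^d/(2\kappa)$ points of $\F_Q^d$.

The Schwartz--Zippel lemma with multiplicities \cite{DKSS13} states that the orders of vanishing of a nonzero polynomial $G$ at the points of $\F_Q^d$ add up to at most $Q^{d-1}\deg G$. Therefore $cD\geq p^mQ/(2\kappa)>M/(2\kappa)$, and we can take $\delta=1/(2\kappa c)$.
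\end{proof}

\section{Exponential sums over domains}

We now prove Theorem \ref{thm:main} for exponential sums over domains. We obtain a single approximating sequence that serves for all rings and all equations at once. This uniformity will be used in Section 4.

\begin{theorem}\label{thm:domain}
For every $\gamma\in\Zh^r$ there is a sequence $\gamma_\nu\in\Z^r$ converging to $\gamma$ with the following property. If $E$ is an exponential sum over a finitely generated domain of characteristic $p$, and $\gamma$ is a profinite zero of $E$, then $E(\gamma_\nu)=0$ for all large $\nu$.
\end{theorem}

The proof takes four steps. We construct the sequence, derive a congruence for $E(\gamma_\nu)$, convert this congruence into an exact unit equation, and finally apply Proposition \ref{prop:unit}.

\begin{proof}
\textbf{Step 1: the sequence.}
The homomorphism $\Z^r\to\Zh/\cS$ given by the scalar product with $\gamma$ has torsion-free image. So its kernel is a direct summand, say of rank $a$. After a change of coordinates in $\mathrm{GL}_r(\Z)$, we may write $\gamma=(s,b)$ with $s\in\cS^a$ and $b\in\Zh^{r-a}$, where
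\begin{equation}\label{eq:indep}
\text{no nontrivial $\Z$-linear combination of the coordinates of $b$ is sparse.}
\end{equation}
Take $N$, $M_\nu$ and $s_\nu$ from Lemma \ref{lem:gap}. Choose $b_\nu\in\Z^{r-a}$ with $b_\nu\equiv b\pmod{M_\nu}$, and put $\gamma_\nu=(s_\nu,b_\nu)$. Then $\gamma_\nu\to\gamma$ and $N\gamma_\nu\equiv N\gamma\pmod{M_\nu}$.

\medskip
\noindent\textbf{Step 2: a congruence.}
Let $E$ be an exponential sum over a finitely generated domain $R$ of characteristic $p$, with profinite zero $\gamma$. The bases of $E$ generate the product of a finite group and a free group $\Gamma$, say of rank $\rho$. The components of the characters in the finite factor are constant near $\gamma$. We absorb these constants into the coefficients, which does not change $E$ near $\gamma$. So we may assume that all characters of $E$ take values in $\Gamma$.

Fix a basis of $\Gamma$. By Remark \ref{rem:rec}(iii), we may enlarge the domain $R$ so that it contains an $N$-th root of each basis element. Then each character of $E$ is the $N$-th power of a character with values in $R^\times$. Write $I_\nu=I_{M_\nu}$. If $x\in\Z^r$ is close to $\gamma$, then $Nx\equiv N\gamma_\nu\pmod{M_\nu}$, and so $E(x)\equiv E(\gamma_\nu)\pmod{I_\nu}$. Since $\gamma$ is a profinite zero, we get
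\begin{equation}\label{eq:cong}
E(\gamma_\nu)\in I_\nu.
\end{equation}

Choose generators of $R$ that include the basis elements of $\Gamma$ and their inverses. Then $u\in\Gamma$ has size at most $\rho\,|\log u|$. Let $\delta$ be as in Lemma \ref{lem:zero}. That lemma applies to $I_\nu$ for all large $\nu$.

Let $\Lambda=\operatorname{Hom}(\Z^{r-a},\Gamma)$, a free abelian group of finite rank, written multiplicatively. Collecting terms, we write
$$E(x,y)=\sum_{\psi\in\Psi}E_\psi(x)\,\psi(y)\qquad(x\in\Z^a,\ y\in\Z^{r-a}),$$
where $\Psi\subseteq\Lambda$ is finite and the $E_\psi$ are exponential sums with bases in $\Gamma$. Consider the elements
$$P_\nu=\sum_{\psi\in\Psi}E_\psi(s_\nu)\,[\psi]$$
of the group ring $R[\Lambda]$, which is a domain. The $R$-algebra homomorphism $\mathrm{ev}_\nu:R[\Lambda]\to R$ given by $[\psi]\mapsto\psi(b_\nu)$ sends $P_\nu$ to $E(\gamma_\nu)$. So it suffices to show that $P_\nu=0$ for all large $\nu$. Suppose not, and pass to a subsequence on which $P_\nu\neq0$.

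\medskip
\noindent\textbf{Step 3: an exact relation.}
Fix a positive integer $H\geq2\rho/\delta$ and a basis of $\Lambda$. Let $\cB_L\subseteq\Lambda$ be the box of elements whose coordinates have absolute value at most $L$. Choose $L_0$ with $\Psi\subseteq\cB_{L_0}$, and then $L$ so large that
\begin{equation}\label{eq:box}
\#\cB_L>(1-H^{-\rho})\,\#\cB_{L+L_0}.
\end{equation}
None of these choices depends on $\nu$.

Divide $(\mathbb{R}/\Z)^\rho$ into $H^\rho$ cubes of side $1/H$. By the pigeonhole principle, there is a subset $B\subseteq\cB_{L+L_0}$ with $\#B\geq H^{-\rho}\,\#\cB_{L+L_0}$ such that the points $M_\nu^{-1}\log\psi(b_\nu)$, for $\psi\in B$, lie in one cube. After passing to a subsequence, $B$ does not depend on $\nu$.

We look for a nonzero $A_\nu\in R[\Lambda]$, supported on $\cB_L$, such that $A_\nu P_\nu$ is supported on $B$. This is a homogeneous linear system with $\#\cB_L$ unknowns and $\#\cB_{L+L_0}-\#B$ equations. By \eqref{eq:box}, there are more unknowns than equations. By Cramer's rule there is a nonzero solution each of whose entries is $0$ or, up to sign, a minor of the matrix of the system. Here the empty minor is $1$.

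There are only finitely many ways to select these minors and signs, so we may assume that the selection does not depend on $\nu$. Each entry of the matrix is either $0$ or $E_\psi(s_\nu)$, with $\psi$ determined by the position of the entry. It follows that
$$0\neq A_\nu P_\nu=\sum_{\psi\in B}C_\psi(s_\nu)\,[\psi],$$
where the $C_\psi$ are exponential sums with bases in $\Gamma$ that \emph{do not depend on $\nu$}. Applying $\mathrm{ev}_\nu$ and using \eqref{eq:cong}, we obtain
$$\sum_{\psi\in B}C_\psi(s_\nu)\,\psi(b_\nu)\in I_\nu.$$

Fix $\psi_0\in B$. By the choice of $B$, for each $\psi\in B$ there is $w_{\psi,\nu}\in\Gamma$ with
\begin{equation}\label{eq:small}
\log w_{\psi,\nu}\equiv\log\psi(b_\nu)-\log\psi_0(b_\nu)\pmod{M_\nu},\qquad|\log w_{\psi,\nu}|\leq M_\nu/H.
\end{equation}
The $M_\nu$-th power of a unit is $1$ modulo $I_\nu$. Hence $\sum_{\psi\in B}C_\psi(s_\nu)w_{\psi,\nu}$ also lies in $I_\nu$. Each $w_{\psi,\nu}$ has size at most $\rho M_\nu/H\leq\delta M_\nu/2$. Each $C_\psi(s_\nu)$ has size $O(1+|s_\nu|)=o(M_\nu)$. So Lemma \ref{lem:zero} gives, for large $\nu$,
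\begin{equation}\label{eq:exact}
\sum_{\psi\in B}C_\psi(s_\nu)\,w_{\psi,\nu}=0.
\end{equation}

\medskip
\noindent\textbf{Step 4: the contradiction.}
Expand each $C_\psi$ into its terms. Then \eqref{eq:exact} becomes a vanishing sum of terms $c\,\varphi(s_\nu)\,w_{\psi,\nu}$. Here $(c,\varphi,\psi)$ runs through a fixed finite list, with $c\in R\setminus\{0\}$, $\varphi\in\operatorname{Hom}(\Z^a,\Gamma)$ and $\psi\in B$.

Partition this sum into minimal vanishing subsums. If each of them involved only one $\psi$, then every $C_\psi(s_\nu)$ would vanish, contrary to $A_\nu P_\nu\neq0$. So some minimal vanishing subsum contains two terms $(c,\varphi,\psi)$ and $(c',\varphi',\psi')$ with $\psi\neq\psi'$. We may assume that the subsum and the two terms are the same for all $\nu$.

Divide this subsum by $\varphi'(s_\nu)w_{\psi',\nu}$. We obtain solutions of one fixed equation as in Proposition \ref{prop:unit}, with no vanishing proper subsum. Their logarithms converge profinitely, by \eqref{eq:small} and because $s_\nu\to s$, $b_\nu\to b$ and $M_\nu\to0$. In particular,
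$$\log\frac{\varphi(s_\nu)\,w_{\psi,\nu}}{\varphi'(s_\nu)\,w_{\psi',\nu}}\longrightarrow D_1s+D_2b\qquad\text{in }\Zh^\rho,$$
where $D_1$ and $D_2$ are the integer matrices of $\log\circ(\varphi/\varphi')$ and $\log\circ(\psi/\psi')$. By Proposition \ref{prop:unit}, this limit lies in $\cS^\rho$. So does $D_1s$, and therefore $D_2b\in\cS^\rho$. But $D_2\neq0$ because $\psi\neq\psi'$. This contradicts \eqref{eq:indep}.
\end{proof}

\section{Rings of prime power characteristic}

In this section we deduce Theorem \ref{thm:main} from Theorem \ref{thm:domain}. For exact solutions, the passage from fields to rings and modules is carried out by Dong and Shafrir \cite{DS26}. We need a reduction that preserves profinite zeros as well.

We will repeatedly use the following elementary fact. If an ideal $\mathfrak{a}$ of a ring contains $p$, then
\begin{equation}\label{eq:power}
y\equiv y'\pmod{\mathfrak{a}}\quad\Longrightarrow\quad y^{p^k}\equiv(y')^{p^k}\pmod{\mathfrak{a}^{k+1}}.
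\end{equation}

\subsection{Witt coordinates}

We write $W_h$ for the Witt vectors of length $h$, and $[\,\cdot\,]$ for the Teichm\"uller lift.

\begin{lemma}\label{lem:witt}
Let $R$ be a finitely generated ring with a nilpotent prime ideal $\mathfrak{p}$ containing $p$, and write $\bar y$ for the class of $y$ in $R/\mathfrak{p}$. Let $V$ be a finitely generated $R$-module on which the elements outside $\mathfrak{p}$ act injectively. Then there are an integer $k$, a finitely generated domain $D\supseteq R/\mathfrak{p}$, and finitely many additive maps $\lambda:V\to W_h(D)$, with $h$ depending on $\lambda$, such that:
\begin{enumerate}
\item the kernels of the maps $\lambda$ have intersection zero;
\item $\lambda(y^{p^k}v)=[\bar y^{p^k}]\,\lambda(v)$ for all $y\in R$ and $v\in V$;
\item for each ideal $J\subseteq D$ of finite index, there is an ideal $I\subseteq R$ of finite index such that all Witt coordinates of the elements of $\lambda(IV)$ lie in $J$.
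\end{enumerate}
\end{lemma}

\begin{proof}
Choose $k$ with $\mathfrak{p}^k=0$. Let $K$ be the residue field of the Artinian local ring $R_{\mathfrak{p}}$. Let $C$ be a Cohen ring of $K$, that is, a complete discrete valuation ring with uniformizer $p$ and residue field $K$. By Cohen's theory \cite[\S29]{Mat86}, there are local homomorphisms $C\to R_{\mathfrak{p}}$ and $C\to W(\overline{K})$ that induce the identity of $K$ and the inclusion $K\subseteq\overline{K}$.

The $C$-module $V_{\mathfrak{p}}$ has finite length and is killed by $p^k$. So it is a finite direct sum of modules $C/p^hC$ with $h\leq k$. For each summand, let $\lambda$ be the composite
$$V\hookrightarrow V_{\mathfrak{p}}\to C/p^hC\hookrightarrow W_h(\overline{K}).$$
This gives (i). Given $y\in R$, choose $c\in C$ with residue $\bar y$. By \eqref{eq:power}, the element $c^{p^k}$ maps to $y^{p^k}$ in $R_{\mathfrak{p}}$ and to $[\bar y^{p^k}]$ in $W_h(\overline{K})$. This gives (ii).

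Let $y_1,\dots,y_l$ generate $R$. As a module over the subring generated by the $y_i^{p^k}$, the module $V$ has finitely many generators $v_j$. Let $D\subseteq\overline{K}$ be generated by $R/\mathfrak{p}$ and the Witt coordinates of all the $\lambda(v_j)$. By (ii), $\lambda(V)\subseteq W_h(D)$.

Finally, let $J\subseteq D$ have finite index. Choose integers $0<\alpha<\beta$ with $\bar y_i^{\alpha p^k}\equiv\bar y_i^{\beta p^k}\pmod J$ for all $i$. The elements $y_i^{\alpha p^k}-y_i^{\beta p^k}$ generate an ideal $I$ of finite index in $R$. By (ii), $\lambda(IV)$ maps to zero in $W_h(D/J)$. This gives (iii).
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\gamma$ be a profinite zero of $E$, and let $(\gamma_\nu)$ be the sequence of Theorem \ref{thm:domain}. We will show that $E(\gamma_\nu)=0$ for all large $\nu$. By Remark \ref{rem:rec}(iii), we may embed $V$ into a finite direct sum of finitely generated modules over finitely generated $R$-algebras, and treat each summand separately. We do this three times.

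Let $f$ be as in Definition \ref{def:rec}. After base change to a finite free $R$-algebra, $f$ is a product of monic linear factors. Its roots are units. By primary decomposition, we may next assume that $V$ has a single associated prime $\mathfrak{p}$. Then $p\in\mathfrak{p}$, the elements outside $\mathfrak{p}$ act injectively on $V$, and a power of $\mathfrak{p}$ kills $V$. Dividing $R$ by this power, we make $\mathfrak{p}$ nilpotent. Lastly, we invert those differences of roots of $f$ that are not in $\mathfrak{p}$.

Group the linear factors of $f$ by their classes modulo $\mathfrak{p}$, and pick one root $\beta$ in each class. This writes $f$ as a product of pairwise comaximal polynomials $f_\beta$. Let $\varepsilon_\beta\in R[T]/(f)$ be the corresponding idempotents. The ideal $(p,T-\beta)$ is nilpotent in $R[T]/(f_\beta)$. So by \eqref{eq:power}, for large $k$ we have
$$T^z=\sum_\beta\beta^z\varepsilon_\beta\quad\text{in }R[T]/(f),\qquad\text{for all }z\in p^k\Z.$$
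We take $k$ at least as large as the integer in Lemma \ref{lem:witt}. Property (ii) of that lemma persists when $k$ increases.

Choose $x_0\in\Z^r$ with $x_0\equiv\gamma\pmod{p^k}$. Substituting each of the shifts $\sigma_j$ for $T$, we find characters $\chi_i:\Z^r\to R^\times$ and elements $v_i\in V$ such that
$$E(x)=\sum_i\chi_i(x-x_0)\,v_i\qquad\text{for all }x\in x_0+p^k\Z^r.$$
For these $x$, each $\chi_i(x-x_0)$ is a $p^k$-th power. So for every map $\lambda$ of Lemma \ref{lem:witt},
\begin{equation}\label{eq:witt}
\lambda(E(x))=\sum_i\big[\,\overline{\chi_i(x-x_0)}\,\big]\,\lambda(v_i).
\end{equation}
We have $[u]\cdot(w_0,w_1,\dots)=(uw_0,u^pw_1,\dots)$, and addition of Witt vectors is given by integer polynomials. Hence the Witt coordinates of the right side of \eqref{eq:witt} are exponential sums in $x$ over the domain $D$. By Lemma \ref{lem:witt}(iii), $\gamma$ is a profinite zero of each of them. By Theorem \ref{thm:domain}, they all vanish at $\gamma_\nu$ for large $\nu$. Since $\gamma_\nu\in x_0+p^k\Z^r$ for large $\nu$, Lemma \ref{lem:witt}(i) gives $E(\gamma_\nu)=0$.

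The last assertion of the theorem follows from Remark \ref{rem:rec}(ii).
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:sun}]
The right side is clearly contained in the left side. Let $u$ be a point of the left side, and write it as the limit of a sequence $u_\nu\in\Gamma^l$. Let $\Gamma_0\subseteq\Gamma$ consist of the elements that are units at every $v\in\Omega$. Only finitely many valuations are nonzero on $\Gamma$, so eventually all $u_\nu$ lie in one coset $u_*\Gamma_0^l$.

Choose a surjective character $\chi:\Z^r\to\Gamma_0^l$. It extends continuously to a map from $\Zh^r$ to the profinite group $\prod_{v\in\Omega}(\mathcal{O}_v^\times)^l$. Write $u_\nu=u_*\chi(x_\nu)$, and pass to a subsequence with $x_\nu\to\gamma$ in $\Zh^r$. Then $u=u_*\chi(\gamma)$.

Let $P_1,\dots,P_k$ be equations of $X$. Let $R$ be a ring of $S$-integers of $K$ that contains $\Gamma$ and the coefficients of the $P_j$, where $S$ is finite, nonempty and contains all places outside $\Omega$. Put $E(x)=(P_j(u_*\chi(x)))_j\in R^k$. Then $E(x_\nu)\to0$ at every place of $\Omega$, so $\gamma$ is a profinite zero of $E$. By Theorem \ref{thm:main}, it is a limit of zeros $\gamma_\nu$. The points $u_*\chi(\gamma_\nu)$ lie in $\Gamma^l\cap X(K)$ and converge to $u$.
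\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:groups}]
We may assume that $R$ is finitely generated. Each $A_i$ is a finite union of cosets of a product of cyclic groups. Moving the coset representatives to the left, we write $A_1\cdots A_k$ as a finite union of sets $h\langle g_1\rangle\cdots\langle g_r\rangle$ with $h,g_i\in G$. It suffices to show that such a set is closed.

Let $g\in G$ lie outside it. The matrix-valued function $E(x)=hg_1^{x_1}\cdots g_r^{x_r}-g$ is recurrent: take for $f$ the product of $T-1$ and the characteristic polynomials of the $g_i$. It has no zero. By Theorem \ref{thm:main}, it has no zero modulo some ideal $I$ of finite index. So the homomorphism from $G$ to the finite group $\mathrm{GL}_d(R/I)$ separates $g$ from the set.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dyn}]
Let $h_1,\dots,h_k$ be equations of $Y$. The polynomials $h_j\circ\Phi^x$ have bounded degree, so they span a finitely generated $R$-module. Composition with $\Phi$ is an automorphism of this module. Apply the Cayley--Hamilton theorem to this automorphism and to its inverse. We find that it is annihilated by a monic polynomial $f_1$, and also by a polynomial $f_2$ with $f_2(0)=1$. For $e>\deg f_2$, the polynomial $f=T^ef_1+f_2$ shows that $E(x)=(h_j(\Phi^x(P)))_j$ is recurrent. Now apply Theorem \ref{thm:main}.
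\end{proof}

\section{Limits of the principle}

We end by examining two possible extensions of Theorem \ref{thm:main}. The first leads back to the conjecture over $\Z$. The second is false.

\subsection{Composite characteristic}

\begin{proposition}
Suppose that the last assertion of Theorem \ref{thm:main} holds for rings of characteristic $6$. Then an equation
$$\sum_{i=1}^ka_i2^{m_i}+\sum_{j=1}^lb_j3^{n_j}=c\qquad(a_i,b_j,c\in\Z)$$
has a solution with $m_i,n_j\in\N$ as soon as it has one modulo every positive integer.
\end{proposition}

\begin{proof}
For $\ell\in\{2,3\}$ put $R_\ell=\F_\ell[t,t^{-1},(1+t)^{-1}]$. The equation $(1+t)^z=1+t^z$ holds in $R_\ell$ exactly when $z\in\{1,\ell,\ell^2,\dots\}$. Over $R=R_2\times R_3$, consider the system
\begin{gather*}
(1+t)^{x_i}=1+t^{x_i}\ \text{ in }R_2,\qquad(1+t)^{y_j}=1+t^{y_j}\ \text{ in }R_3,\\
t^{\sum a_ix_i+\sum b_jy_j}=t^c\ \text{ in }R_2.
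\end{gather*}
Its solutions correspond to those of the given equation. Let $I\subseteq R$ have finite index. A solution of the given equation modulo the order of $t$ in $(R/I)^\times$ yields a solution of the system modulo $I$. The proposition follows.
\end{proof}

The conclusion is a case of Skolem's conjecture in the form stated by Bert\'ok and Hajdu \cite{BH16}. As far as we know, it is open for general $k$ and $l$.

\subsection{A counterexample on a semiabelian variety}

For $r=1$, Theorem \ref{thm:main} gives a local--global principle for the intersection of a cyclic subgroup of a torus with a subvariety. Xie and Yang \cite[Section 5]{XY24} exploited the fact that one Frobenius map can act as $q^2$ on a torus and as $q$ on a supersingular elliptic curve. The same mismatch destroys the principle on a product of the two.

Let $A$ be a supersingular elliptic curve over $\F_{q^2}$ whose Frobenius endomorphism is multiplication by $q$. Any supersingular curve has this property over a suitable finite field. Let $t$ be a function on $A$ with a pole at the origin. Let $U=\operatorname{Spec}R$ be the complement of the zeros and poles of $t$, and let $\xi\in A(R)$ be the inclusion of $U$. The graph $Y=\{(t(P),P)\mid P\in U\}$ is a closed subvariety of $G=\mathbb{G}_m\times A$.

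\begin{proposition}
Let $g=(t,q\xi)\in G(R)$. The group generated by $g$ meets $Y$ modulo every ideal of finite index of $R$, but it does not meet $Y(R)$.
\end{proposition}

\begin{proof}
The point $(t,\xi)$ lies on $Y$, and $Y$ is stable under Frobenius. So $(t^{q^{2k}},q^k\xi)\in Y(R)$ for all $k\in\N$. The multiple $q^{2k}\cdot g=(t^{q^{2k}},q^{2k+1}\xi)$ differs from this point by $(1,\,q^k(q^{k+1}-1)\xi)$. Let $I$ have finite index, and take $k=\nu!-1$ with $\nu$ large. Then $q^k(q^{k+1}-1)$ is divisible by the order of $A(R/I)$. So $q^{2k}\cdot g$ lies on $Y$ modulo $I$.

Now suppose that $x\cdot g\in Y(R)$ for an integer $x$. Then $x\neq0$, since the origin is not in $U$. Moreover $t^x=t\circ[qx]$ as functions on $A$. Comparing degrees gives $|x|=q^2x^2$, which is impossible.
\end{proof}

Translation by $g$ is a bounded-degree automorphism in the sense of \cite{XY24}. Hence Corollary \ref{cor:dyn} does not extend to bounded-degree automorphisms of arbitrary quasi-projective varieties.

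\end{document}
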